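\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\ob}{\overline{\omega}}

\newtheorem{thm}{Theorem}
\newtheorem*{thms}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
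\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{remark}{Remark}

\begin{document}

\title[Newforms of half-integral weight in every degree]
{Newforms of half-integral weight in every degree: the Jacobi vectors of
all irreducible representations of $\Mp_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a theory of newforms for the metaplectic group $\Mp_{2n}$ over any
$p$-adic field, dyadic fields included. It covers all irreducible genuine
representations, whether or not they are tempered or generic. We determine
which of them have Jacobi vectors. For these we show that the first such
vector is unique, occurs at the Artin conductor, and produces all the others
by index raising. We also find all relations among the oldforms; they are
governed by the common poles of $L(s,\pi)$ and $L(1-s,\pi)$. This yields an
Atkin--Lehner decomposition of the full space of Siegel--Jacobi cusp forms of
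any degree, weight and scalar index.
\end{abstract}
\maketitle

\section{Introduction}
Let $n$ be a positive integer and $F$ a finite extension of $\Q_p$. The theory
of Atkin and Lehner~\cite{AL} attaches to a representation of $\GL_2$ a single
vector, whose level is the conductor and from which the vectors of higher
level are obtained. In half-integral weight, Kohnen~\cite{Kohnen} used Niwa's
isomorphism~\cite{Niwa} to build such a theory in the plus space of level
$4M$, with $M$ odd and square-free. Baruch and Purkait~\cite{BP}, working with
local Hecke algebras as Loke and Savin~\cite{LS} had done, found the subspace
that matches the newforms of level $2M$, and later treated level
$8M$~\cite{BP8}. Higher levels have been studied locally by Roberts and
Schmidt~\cite{RSMp}, by Ishimoto~\cite{Ish1,Ish2}, and by Baruch, Karameris
and Purkait~\cite{BKP}. All of this concerns the group of rank one. Even
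there, the space of newforms for subgroups of type $\Gamma_0$ need not be one
dimensional.

Skoruppa and Zagier~\cite{SZ} showed that in degree one the picture is uniform
if one regards forms of half-integral weight as Jacobi forms~\cite{EZ} and
lets the index play the role of the level. Index one gives back the plus
space. We take this point of view in every degree. Locally it means that we
tensor a genuine representation $\pi$ of $\Mp_{2n}(F)$ with a Weil
representation and take the vectors fixed by a compact subgroup of the Jacobi
group. We obtain finite dimensional spaces $J_m(\pi)$, $m\ge0$, of
\emph{Jacobi vectors of level $m$}. A polynomial algebra
$\RR=\bigoplus_j\RR_j$ of index raising operators, with one generator of
degree one and $n$ of degree two, acts on $\bigoplus_m J_m(\pi)$.

In degree $n>1$ it is not enough to understand tempered or generic
representations. The spaces of cusp forms contain lifts whose local components
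are neither, and the oldforms coming from a lift satisfy linear relations. Our
purpose is to treat every irreducible $\pi$ and to find all these relations.

The closest results that we know of are for linear groups. For $\GL_n$,
generic representations were treated by Jacquet, Piatetski-Shapiro and
Shalika~\cite{JPSS} and by Reeder~\cite{Reeder}, and the others by Kondo and
Yasuda~\cite{KY}. Roberts and Schmidt~\cite{RS} determined the paramodular
vectors in all irreducible representations of $\SO_5$. For generic
representations of $\SO_{2n+1}$ there is a conjecture of Gross~\cite{Gross};
see Tsai~\cite{Tsai} and Cheng~\cite{Cheng}. From \cite{JPSS,RS,Tsai} we take
the use of the mirabolic group and of zeta integrals in $n$ variables. The
idea of proving that a restriction is projective over a Hecke algebra is
familiar from Chan and Savin~\cite{ChanSavin}. Our induction for standard
modules is modelled on one of M{\oe}glin and Waldspurger~\cite{MW}.

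Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:module} we embed
all the spaces $J_m(\pi)$ in one finitely generated module over a ring of
Laurent polynomials, and decide when they vanish. In Section~\ref{sec:new} we
construct the newform, first for tempered representations and then for
standard modules. Section~\ref{sec:rel} determines the relations among
oldforms. Section~\ref{sec:global} translates the results to classical Jacobi
forms (Theorem~\ref{thm:global}) and gives examples. Three computations with
the Weil representation are placed in the appendix.

To state the main result, let $a(\pi)$ be the Artin conductor of the
$L$-parameter of $\pi$, and let $q$ be the size of the residue field. Write
$L(s+\frac12,\pi)=P(q^{-s})^{-1}$, and let $m_\beta$ be the multiplicity of
$\beta$ as a root of the polynomial $P$. Put
\begin{equation}\label{eq:d}
d(\pi)=\sum_{\{\beta,\beta^{-1}\},\ \beta\ne\pm1}\min(m_\beta,m_{\beta^{-1}})
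+\left\lfloor\frac{m_1}{2}\right\rfloor
+\left\lceil\frac{m_{-1}}{2}\right\rceil .
\end{equation}

\begin{thms}
Let $\pi$ be an irreducible genuine representation of $\Mp_{2n}(F)$.
\begin{enumerate}
\item Some $J_m(\pi)$ is nonzero if and only if, for some $0\le j\le n$, the
Jacquet module of $\pi$ for $\GL_j\times\Mp_{2n-2j}$ has an irreducible
subquotient $\tau\otimes\sigma$ in which $\sigma$ is generic and $\tau$ is
unramified with all exponents $\le-\frac12$. This holds for every generic
$\pi$, and fails for every tempered $\pi$ that is not generic.
\end{enumerate}
Assume that this condition holds, and put $a=a(\pi)$ and $d=d(\pi)$.
\begin{enumerate}
\setcounter{enumi}{1}
\item We have $J_m(\pi)=0$ for $m<a$, $\dim J_a(\pi)=1$, and
$J_{a+j}(\pi)=\RR_jJ_a(\pi)$ for all $j\ge0$.
\item For all $j\ge0$,
\[
\dim J_{a+j}(\pi)=
\begin{cases}
0&\text{if $j$ is odd and $P(-1)=0$,}\\[2pt]
\dbinom{n-d+\lfloor j/2\rfloor}{n-d}&\text{otherwise.}
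\end{cases}
\]
\end{enumerate}
\end{thms}

\section{Preliminaries and Notation}\label{sec:prelim}
Let $\OO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. Let
$\psi$ be a character of $F$ of conductor $\OO$. Representations are smooth
and complex. For a compact group $K$ we write $\av_K$ for the projection onto
$K$-fixed vectors.

Let $W=X\oplus Y$ be a symplectic space, with dual bases $\xi_1,\dots,\xi_n$
of $X$ and $\eta_1,\dots,\eta_n$ of $Y$. Let $X_0$ and $Y_0$ be their
$\OO$-spans. Put $G=\Sp(W)$ and let $\Mp_{2n}$ be its metaplectic double
cover. The Heisenberg group is $W\times F$ with the law
\[
(w,t)(w',t')=(w+w',\,t+t'+\langle w,w'\rangle).
\]
Let $\omega$ be the Weil representation of $\Mp_{2n}\ltimes(W\times F)$ with
central character $\psi$, realized on the Schwartz functions on $Y$. Let $\ob$
be its complex conjugate. As we may rescale the symplectic form, the condition
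on the conductor of $\psi$ costs nothing.

For $m\in\Z$ put
\[
L_m=X_0\oplus\varpi^mY_0,\qquad K_m=\Sp(L_m),\qquad
\Gamma_m=K_m\cap K_{m+1}.
\]
Then $K_m$ is hyperspecial and $\Gamma_m$ is a Siegel parahoric subgroup. Let
$\pi$ be a genuine representation of $\Mp_{2n}$ of finite length. The product
$\Pi=\pi\otimes\ob$ is a representation of the Jacobi group
$G\ltimes(W\times F)$. If $L$ is a lattice with
$\langle L,L\rangle\subset\OO$, then $w\mapsto(w,0)$ defines an action of the
abelian group $L$ on $\Pi$. We define
\[
\MM_m(\pi)=\Pi^{K_m}\quad(m\in\Z),\qquad
J_m(\pi)=\Pi^{K_m\ltimes L_m}\quad(m\ge0).
\]
Both functors are exact. The space $J_m(\pi)$ is finite dimensional, because
$\ob^{L_m}$ is. For $n=0$ we have $J_m=\C$ for all $m\ge0$. We put
\[
h_\pi(t)=\sum_{m\ge0}\dim J_m(\pi)\,t^m .
\]

Let $\bP_j$ be the stabilizer in $G$ of the span of $\xi_1,\dots,\xi_j$, and
$\bN_j$ its unipotent radical. The cover of $\GL_n=\GL(X)$ acts on the value
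at $0$ of a function in $\omega$ by $|\det|^{1/2}$ times a unitary genuine
character. We use that character to identify genuine representations of the
cover of $\GL_j$ with representations of $\GL_j$. With this convention,
$\rho\rtimes\sigma$ and $r_j(\pi)$ denote normalized induction and the
normalized Jacquet module for $\bP_j$. Normalized induction for general linear
groups is written $\times$.

If $\delta$ is essentially square integrable, for instance a character of
$F^\times$, its exponent $e(\delta)$ is the real number for which
$\delta|\det|^{-e(\delta)}$ is unitary. The exponents of an unramified
irreducible representation of $\GL_j$ are those of the characters in its
cuspidal support.

Put $y_0=\eta_n/2$. The group $\bN_n$ acts by a character on the value at
$y_0$ of a function in $\omega$. Extend it to a non-degenerate character of
the maximal unipotent subgroup, using $\psi$ on the simple root groups of
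$\GL_n$. \emph{Whittaker functionals and genericity always refer to this
character.} We use the uniqueness of Whittaker functionals, their heredity
under induction, and the holomorphy of the Jacquet integral; see
\cite{Szpruch1,Szpruch2,Banks}.

A \emph{standard module} is a representation
\begin{equation}\label{eq:standard}
\Sigma=\delta_1\times\dots\times\delta_r\rtimes\sigma,\qquad
e(\delta_1)\ge\dots\ge e(\delta_r)>0,
\end{equation}
with the $\delta_i$ essentially square integrable and $\sigma$ irreducible
tempered. Every irreducible genuine $\pi$ is the Langlands quotient of a
standard module.

Gan and Savin~\cite{GS} attach to $\pi$ an $L$-parameter $\phi_\pi$, namely
the parameter \cite{Arthur,JS} of its theta lift to a special orthogonal group
in $2n+1$ variables. Their restriction to odd $p$ is removed by \cite{GT}. We
normalize the lift so that the anisotropic line of the split quadratic space
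gives $\omega$. With $x=q^{-s}$ and $a$, $P$ as in the introduction,
\begin{equation}\label{eq:gamma}
\gamma(x):=\gamma(s+\tfrac12,\phi_\pi,\psi)
=\varepsilon\,x^{a}\,\frac{P(x)}{P(x^{-1})},\qquad\varepsilon=\pm1 .
\end{equation}
We need the following facts from \cite[Theorems 1.3 and 1.4]{GS} and the
multiplicativity of $\gamma$-factors.
\begin{itemize}
\item[(F1)] The Langlands quotient of \eqref{eq:standard} has parameter
$\phi_\sigma\oplus\bigoplus_i(\phi_{\delta_i}\oplus\phi_{\delta_i}^\vee)$. If
the $\delta_i$ are unitary instead, every irreducible summand has this
parameter. Tempered representations have bounded parameters, so for them every
root of $P$ has absolute value $>1$.
\item[(F2)] The function $\gamma(x)$ depends only on the cuspidal support of
$\pi$.
\item[(F3)] If $\sigma$ is generic, the Langlands quotient $\pi$ lifts to the
split orthogonal group. In that case $\varepsilon$ is determined by the
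central character of $\pi$.
\end{itemize}
For a standard module, $a$ and $P$ are those of its Langlands quotient.

\section{A module over the local Hecke algebra}\label{sec:module}
Let
\[
S=\C[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n},\qquad
H=\C[u_1,\dots,u_n]^{S_n},\qquad u_i=x_i+x_i^{-1}.
\]
The ring $S$ is finite and flat over $H$. Its trace is
$\Tr f=\sum f(x_1^{\pm1},\dots,x_n^{\pm1})$, summed over all $2^n$ choices of
signs. Let $H^{\le k}$ be the space of elements of $H$ of degree at most $k$
in each $u_i$. These are the polynomials of degree at most $k$ in the
elementary symmetric functions of the $u_i$. We put
\begin{gather*}
U=x_1\cdots x_n,\qquad V=\prod_i(1+x_i),\qquad\text{so that}\quad
V^2=U\prod_i(2+u_i),\\
D=\prod_i(1-x_i)\prod_{i<j}(1-x_ix_j),\qquad
\Delta=\prod_i(1-q^{-1}x_i)\prod_{i<j}(1-q^{-1}x_ix_j).
\end{gather*}
Let $\DD$ be the set of points with $0<|x_i|\le1$ for all $i$. Note that
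$\Delta$ has no zero on $\DD$.

\subsection{Index raising operators}
We identify $S$ with the spherical Hecke algebra of $\GL_n$, so that it acts
on an unramified principal series $\chi_1\times\dots\times\chi_n$ by
evaluation at $x_i=\chi_i(\varpi)^{-1}$. Thus $|x_i|=q^{e(\chi_i)}$. Consider
the $S$-module
\[
\NN=\NN(\pi)=r_n(\Pi)^{\GL_n(\OO)},
\]
where $\Pi$ is regarded as a representation of $G$.

We recall two facts that hold for any smooth representation of $G$. First, the
natural map $\Pi^{\Gamma_m}\to\NN$ is bijective; this follows from the same
statement for the Iwahori subgroup \cite[Theorem 7.9]{BK}. We may therefore
regard every $\MM_m$ as a subspace of $\NN$, and $\av_{K_m}$ as a projection
of $\NN$ onto $\MM_m$. The ring $H$ acts through the centre of the Iwahori
Hecke algebra. So this projection is $H$-linear, and $H$ acts on $\MM_m$ as
the spherical Hecke algebra of $(G,K_m)$.

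Second, we have Macdonald's formula (see \cite{HKP}):
\begin{equation}\label{eq:macdonald}
\av_{K_m}(fv)=\Tr(cf)\,v\qquad(f\in S,\ v\in\MM_m).
\end{equation}
Here $c$ is the constant multiple of $\Delta/D$ with $\Tr c=1$. The roots of
$\GL_n$ contribute only a constant to the formula, since $f$ is symmetric.

\begin{lem}\label{lem:UV}
We have $U\MM_m=\MM_{m+2}$. For $v\in\MM_m$, the vectors $\av_{K_{m+1}}v$ and
$\av_{K_{m-1}}v$ of $\Pi$ are equal to $Vv$ and $U^{-1}Vv$, up to positive
constants.
\end{lem}
\begin{proof}
Let $h$ be the scalar $\varpi^{-1}\in\GL_n$. Then $hL_m=\varpi^{-1}L_{m+2}$,
and $h$ acts on $\NN$ as a positive multiple of $U$. This gives the first
statement.

The lattices $gL_m$ with $g\in K_{m+1}$ correspond to the Lagrangians of
$\varpi^{-1}L_{m+1}/L_{m+1}$. By the Iwasawa decomposition, $gv$ has the same
image in the Jacquet module as $Av$, where $A\in\GL_n$ satisfies
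$AX_0=gL_m\cap X$. A lattice between $X_0$ and $\varpi^{-1}X_0$, containing
$X_0$ with index $q^i$, arises from $q^{(n-i)(n-i+1)/2}$ Lagrangians. The sum
over these lattices acts as $q^{i(n+1)/2+i(n-i)/2}$ times the $i$-th
elementary symmetric function of $x$. The total power of $q$ is $n(n+1)/2$ for
every $i$. So $\av_{K_{m+1}}v$ is a positive multiple of $Vv$.

Finally, there is $\kappa\in K_m$ with $\kappa L_{m+1}=\varpi L_{m-1}$. Then
$\kappa h\in K_{m-1}$, and so
$\av_{K_{m-1}}v=\kappa\av_{K_{m+1}}v=h^{-1}\av_{K_{m+1}}v$.
\end{proof}

Define subspaces of $S$ by
\[
\RR_{2k}=U^kH^{\le k},\qquad \RR_{2k+1}=VU^kH^{\le k}\qquad(k\ge0),
\]
and put $\RR_j=0$ for $j<0$. Their direct sum $\RR$ is a graded polynomial
algebra, and
\begin{equation}\label{eq:dimR}
\sum_j\dim\RR_j\,t^j=\frac1{(1-t)(1-t^2)^n}.
\end{equation}
Since the Satake transform is triangular, $H^{\le k}$ is spanned by the double
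cosets $K_mgK_m$ with $gL_m\supset\varpi^kL_m$. By Lemma~\ref{lem:UV}, every
element of $\RR_j$ therefore acts on $\MM_m$ as a linear combination of the
maps
\begin{equation}\label{eq:raise}
v\mapsto\av_{K_{m+j}}(gv),\qquad g\in G,\quad gL_m\supset L_{m+j}.
\end{equation}
In particular $\RR_jJ_m\subset J_{m+j}$. These are the \emph{index raising
operators}.

\subsection{Support}
Let $D_j(\pi)$ be the representation of $\GL_j$ obtained from $r_j(\pi)$ by
taking Whittaker coinvariants on the factor $\Mp_{2n-2j}$. It has finite
length. Write $S^{(k)}$ for the ring $S$ in $k$ variables. By the
Casselman--Shalika formula~\cite{CS}, the spherical vectors of the
Gelfand--Graev representation of $\GL_k$ form a free $S^{(k)}$-module of rank
one. So Lemma~\ref{lem:A1} gives a filtration
$\NN_0\subset\dots\subset\NN_n=\NN$ with
\begin{equation}\label{eq:filtration}
\NN_j/\NN_{j-1}\cong
\bigl(D_j(\pi)|\det|^{1/2}\bigr)^{\GL_j(\OO)}\otimes S^{(n-j)} .
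\end{equation}
In particular $\NN$ and the $\MM_m$ are finitely generated over $H$. The
module $\NN_0$ is free over $S$, and its rank is the dimension of the space of
Whittaker functionals.

A point $x$ lies in the support of \eqref{eq:filtration} exactly when $j$ of
its coordinates are
\begin{equation}\label{eq:support}
q^{1/2}\chi_1(\varpi)^{-1},\ \dots,\ q^{1/2}\chi_j(\varpi)^{-1},
\end{equation}
where $\chi_1,\dots,\chi_j$ is the cuspidal support of an unramified $\tau$,
and $\tau\otimes\sigma$ is an irreducible subquotient of $r_j(\pi)$ with
$\sigma$ generic.

We now compare $\MM_m$ with $\NN$. Call a point of $\DD$ \emph{reduced} if its
coordinates include no pair $\beta,\beta^{-1}$ with $\beta\ne\pm1$. Every
maximal ideal of $H$ lies below a reduced point.

\begin{lem}\label{lem:summand}
Let $x$ be a reduced point above the maximal ideal $\mathfrak m$ of $H$. Then
the completion of $\MM_m$ at $\mathfrak m$ is isomorphic to a direct summand
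of the completion of $\NN$ at $x$, as a module over
$\widehat H_{\mathfrak m}$.
\end{lem}
\begin{proof}
The $\mathfrak m$-adic completion of $S$ is the product of its completions at
the points above $\mathfrak m$. Suppose that $f$ lies in the factor
$\widehat S_x$ and that $\Tr(cf)$ is a unit. Then $v\mapsto fv$ maps the
completion of $\MM_m$ to $\widehat\NN_x$, and it has a left inverse by
\eqref{eq:macdonald}. So it is enough to find such an $f$.

Let $B$ be the set of coordinates of $x$. Define a holomorphic germ $g(y)$
along $B\cup B^{-1}$ as follows. Put $g=1$ near $\pm1$, put $g=1-y$ near the
other points of $B$, and put $g=0$ near the other points of $B^{-1}$. Then
\[
\frac{g(y)}{1-y}+\frac{g(y^{-1})}{1-y^{-1}}=1 .
\]
The germ $\prod_ig(x_i)$ vanishes near every point above $\mathfrak m$ other
than $x$, and $\Delta(x)\neq0$. So
\[
f=\Delta^{-1}\prod_ig(x_i)\prod_{i<j}(1-x_ix_j)
\]
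lies in $\widehat S_x$. We have
$\Tr(f\Delta/D)=\Tr\prod_i\bigl(g(x_i)/(1-x_i)\bigr)=1$.
\end{proof}

\begin{prop}\label{prop:criterion}
Some $J_m(\pi)$ is nonzero if and only if the support of $\NN$ meets $\DD$.
\end{prop}
\begin{proof}
Every vector of $\MM_m$ is fixed by some $\varpi^kL_m$, so
\begin{equation}\label{eq:union}
\MM_m=\bigcup_{k}U^{-k}J_{m+2k}.
\end{equation}
Thus the question is whether $\MM_0\oplus\MM_1$ is nonzero. If it is, then
Lemma~\ref{lem:summand} gives a point of $\DD$ in the support of $\NN$.

Conversely, let $x\in\DD$ be in the support, above $\mathfrak m$. Then
$\NN/\mathfrak m\NN$ is a finite dimensional module over the Hecke algebra of
$(G,\Gamma_0)$, and $x$ is an eigenvalue of $S$ on one of its simple
subquotients. Hence $\Pi|_G$ has an irreducible subquotient $\tau$ such that
$r_n(\tau)$ has the unramified representation with parameter $x$ as a
subquotient. That representation embeds in $\chi_1\times\dots\times\chi_n$
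with $e(\chi_1)\le\dots\le e(\chi_n)\le0$. So $\tau$ embeds in the principal
series of $G$ induced from $\chi_1\otimes\dots\otimes\chi_n$.

This principal series is the restriction of an antidominant unramified
principal series of $\GSp_{2n}$. The latter has a unique irreducible
subrepresentation, which is spherical~\cite{Kato}. By Clifford theory $\tau$
has a vector fixed by a $\GSp_{2n}$-conjugate of $K_0$. Every such conjugate
is $G$-conjugate to $K_0$ or $K_1$.
\end{proof}

\begin{cor}\label{cor:tempered}
Let $\pi$ be irreducible and tempered. Then $\NN/\NN_0$ has no support in
$\DD$, and each $\MM_m$ is a projective $H$-module. It is nonzero if and only
if $\pi$ is generic.
\end{cor}
\begin{proof}
For $j\ge1$, Casselman's criterion shows that the product of the numbers
\eqref{eq:support} has absolute value at least $q^{j/2}$. So $\NN$ agrees with
the free module $\NN_0$ at every point of $\DD$, and Lemma~\ref{lem:summand}
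gives projectivity. By Proposition~\ref{prop:criterion}, some $\MM_m$ is
nonzero exactly when $\pi$ is generic. In that case all of them are nonzero,
because $V:\MM_m\to\MM_{m+1}$ is injective when $\MM_m$ is torsion-free.
\end{proof}

Part (1) of the main theorem follows from Proposition~\ref{prop:criterion},
the description \eqref{eq:support} and Corollary~\ref{cor:tempered}.

\subsection{Zeta integrals}\label{sec:zeta}
In this subsection we assume that $\pi$ has a one dimensional space of
Whittaker functionals, and that the $H$-modules $\MM_m$ are nonzero and
torsion-free. Let $\ell$ be the tensor product of a nonzero Whittaker
functional with evaluation at $y_0$. It is an $\bN_n$-invariant functional on
$\Pi$. For $w\in\NN$ put
\[
Z(w)=\sum_{\mu_1\ge\dots\ge\mu_n}
\delta_B^{-1/2}(\varpi^\mu)\,\ell(\varpi^\mu w)\,s_\mu(x).
\]
Here $\varpi^\mu\in\GL_n$ is diagonal, $\delta_B$ is the modulus character of
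the Borel subgroup of $G$, and $s_\mu$ is the Schur function. For
$\xi=\sum t_i\xi_i\in X$ we have
\begin{equation}\label{eq:Xaction}
\ell(\varpi^\mu\xi w)=\psi(\pm\varpi^{\mu_n}t_n)\,\ell(\varpi^\mu w).
\end{equation}
So $\mu_n$ is bounded below in the sum, and $Z(w)\in\C[[x]][U^{-1}]$.

The sum is the integral of a Whittaker function on $\GL_n$ against the
unramified one. Hence $Z$ is $S$-linear and maps $\NN_0$ isomorphically onto
$S$. By \eqref{eq:filtration}, $Z(w)$ is a rational function on the torus,
regular outside the support of $\NN/\NN_0$. The kernel of $Z$ is the torsion
submodule of $\NN$. Torsion over $S$ is the same as torsion over $H$, as one
sees by taking norms. So $Z$ is injective on each $\MM_m$.

\begin{lem}\label{lem:trace}
For $0\ne v\in\MM_m$ and $w\in\NN$ we have
\[
Z(\av_{K_m}w)=\Tr\bigl(cZ(w)/Z(v)\bigr)\,Z(v).
\]
In particular $\MM_m$ has rank one over $H$.
\end{lem}
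\begin{proof}
As $\NN$ has rank one over $S$, there are $0\ne T\in H$ and $f\in S$ with
$Tw=fv$. Now apply \eqref{eq:macdonald}.
\end{proof}

The next lemma lets us see the action of the Heisenberg group on $Z$.

\begin{lem}\label{lem:lower}
Let $m,k\ge0$, and let $v\in\MM_m$ be fixed by $\varpi^{k+1}L_m$. Put
$v'=\av_{\varpi^kX_0}v$. Then $v'$ is fixed by $\Gamma_m$, the series $Z(v')$
consists of the terms of $Z(v)$ with $\mu_n\ge-k$, and
\[
(q^n+1)\av_{K_m}v'=v+q^n\av_{\varpi^kL_m}v .
\]
\end{lem}
\begin{proof}
We have $v'=\av_{\varpi^kL_{m+1}}v$, which gives the first statement. The
second follows from \eqref{eq:Xaction}.

Decompose $v=\sum v_\chi$ under the characters $\chi$ of
$\varpi^kL_m/\varpi^{k+1}L_m$. The group $K_m$ permutes the $q^{2n}-1$
nontrivial characters transitively. So for $\chi\ne1$ we have
$\av_{K_m}v_\chi=(v-v_1)/(q^{2n}-1)$. The vector $v'$ is the sum of
$v_1=\av_{\varpi^kL_m}v$ and of $q^n-1$ other components. This gives the
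formula.
\end{proof}

\begin{cor}\label{cor:level}
For $m\ge0$ we have $J_m=\{v\in\MM_m: Z(v)\in\C[[x]]\}$.
\end{cor}
\begin{proof}
One inclusion follows from \eqref{eq:Xaction}. Conversely, suppose that
$Z(v)\in\C[[x]]$ and that $v$ is fixed by $\varpi^{k+1}L_m$ with $k\ge0$. In
the notation of Lemma~\ref{lem:lower} we have $Z(v')=Z(v)$. So
$\av_{K_m}v'=v$ by Lemma~\ref{lem:trace}, and hence $v$ is fixed by
$\varpi^kL_m$. Repeating this step we reach $L_m$.
\end{proof}

\section{The newform}\label{sec:new}
For a polynomial $P$ in one variable we write $P^\otimes=\prod_iP(x_i)$.

\subsection{Tempered representations}
Let $\pi$ be irreducible, tempered and generic, and let $v\in\MM_0$. By the
Iwasawa decomposition, $Z(v)$ is the Rankin--Selberg integral for
$\Mp_{2n}\times\GL_n$ of \cite{GPR,GRS}. It is taken against the spherical
section induced from the unramified representation of $\GL_n$ with Satake
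parameters $x_i$. Put $Z^*=Z/\Delta$. The local functional equation of this
integral reads
\begin{equation}\label{eq:FE}
Z^*(v)(x^{-1})=\kappa\,U^{r}\prod_i\gamma(x_i)\cdot Z^*(v)(x),
\end{equation}
where $\kappa\ne0$ is a constant and $r$ is an integer that does not depend on
$\pi$.

Here we use Kaplan's theorem~\cite{Kaplan} that the $\gamma$-factor of the
integral is multiplicative and equals the Langlands--Shahidi factor. By
\cite{GS,JS} this is the factor \eqref{eq:gamma}; see also \cite{ILM}. The
quotient $\Delta(x)/\Delta(x^{-1})$ is the effect of the normalized
intertwining operator on the spherical section, by the Gindikin--Karpelevich
formula. The factor $\kappa U^r$ collects the signs and powers of $|2|$ in the
normalizations, and we shall determine $r$ below.

\begin{prop}\label{prop:tempered}
Let $\pi$ be irreducible, tempered and generic, and let $a=a(\pi)$. For every
$m\ge0$, the map $Z$ is an isomorphism of $J_m(\pi)$ onto
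$\RR_{m-a}\cdot\Delta/P^\otimes$.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:tempered} and Lemma~\ref{lem:trace}, the module $\MM_m$
is projective of rank one over the polynomial ring $H$. So it is free. Let
$v_m$ be a generator and put $R_m=Z^*(v_m)P^\otimes$.

We first restrict the zeros and poles of $R_m$. Since $Z(\NN)\supset S$,
Lemma~\ref{lem:trace} shows that $c/Z(v_m)$ lies in the inverse different of
$S$ over $H$. The different is generated by the Jacobian, which is $DV$ up to
a unit. Therefore
\begin{equation}\label{eq:zeros}
VP^\otimes/R_m\in S .
\end{equation}
On the other hand $R_m$ is regular on $\DD$, by Corollary~\ref{cor:tempered}.
Its poles lie in the support of $\NN/\NN_0$ or among the zeros of $\Delta$. So
they lie on hypersurfaces $x_i=\beta$ with $|\beta|>1$, or $x_ix_j=q$. In
particular the order of $R_m$ along $V=0$ is $0$ or $1$.

By \eqref{eq:gamma} and \eqref{eq:FE}, $R_0(x^{-1})$ is a constant multiple of
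$U^{a+r}R_0(x)$. So the divisor of $R_0$ on the torus is stable under
inversion. The inverse of each possible polar hypersurface meets $\DD$, so
$R_0$ has no poles. By \eqref{eq:zeros} and (F1), it has no zeros except
possibly $V=0$. After scaling, we get
\[
R_0=U^bV^\epsilon,\qquad\epsilon\in\{0,1\},\qquad 2b+\epsilon=-(a+r).
\]
Next, $V\MM_0\subset\MM_1$ and $V\MM_1\subset U\MM_0$, and $V^2/U$ is
irreducible in $H$. So $R_1$ is a constant multiple of $VR_0$ or of
$UV^{-1}R_0$. The order along $V=0$ decides which. It follows that for every
$m$ we may take
\[
R_m=U^{b_m}V^{\epsilon_m},\qquad\epsilon_m\in\{0,1\},\qquad
2b_m+\epsilon_m=m-a-r .
\]
The polynomials in $R_mH$ form exactly the space $\RR_{m-a-r}$. Since
$\Delta/P^\otimes$ is a unit in $\C[[x]]$, Corollary~\ref{cor:level} gives
$Z(J_m)=\RR_{m-a-r}\,\Delta/P^\otimes$.

It remains to show that $r=0$. Take for $\pi$ an irreducible principal series
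induced from unitary unramified characters, so that $a=0$. By
Lemma~\ref{lem:A3} and \eqref{eq:dimR} we have $\dim J_m(\pi)=\dim\RR_m$.
Hence $\dim\RR_{m-r}=\dim\RR_m$ for all $m\ge0$, which forces $r=0$.
\end{proof}

\subsection{Standard modules}
For a standard module the support of $\NN/\NN_0$ may meet $\DD$, so the
argument above does not apply. We first rule out torsion.

\begin{prop}\label{prop:torsionfree}
For every standard module $\Sigma$, the $H$-module $\MM_m(\Sigma)$ is
torsion-free.
\end{prop}
\begin{proof}
We use induction on the number of factors $\delta_i$ in \eqref{eq:standard},
for all $n$ at once. If there are none, we use Corollary~\ref{cor:tempered}.
Otherwise write $\Sigma=\delta_1\rtimes\Sigma'$, with $\delta_1$ a
representation of $\GL_k$.

Let $F_i$ be the module of spherical vectors in the representation
$\FF_i(\Sigma')$ of Lemma~\ref{lem:A2}. We claim that it is torsion-free over
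the ring $H$ in $n-k+i$ variables. For $i=0$ it is $\MM_m(\Sigma')$. For $i>0$
it is $\MM_m(\rho\rtimes\Sigma')$, by that lemma, where $\rho$ is any unitary
supercuspidal representation of $\GL_i$ that is not unramified. Choose $\rho$
not linked to any of the $\delta_j$. Then
\[
\rho\rtimes\Sigma'\cong
\delta_2\times\dots\times\delta_r\rtimes(\rho\rtimes\sigma)
\]
is a direct sum of standard modules with fewer factors. The claim follows by
induction.

The nonzero derivatives of $\delta_1$ are essentially square
integrable~\cite{Zel}. So they can be unramified only on $\GL_0$ or $\GL_1$.
By Lemma~\ref{lem:A2}, either $\MM_m(\Sigma)=F_k$ and we are done, or
$\delta_1^{(k-1)}$ is an unramified character $\chi$. In the second case
$e(\chi)\ge e(\delta_1)$, and there is an exact sequence
\[
0\longrightarrow F_k\longrightarrow\MM_m(\Sigma)\longrightarrow
F_{k-1}\longrightarrow0 .
\]
Here $H$ acts on $F_{k-1}$ through the substitution
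$x_1=\beta:=q^{-1/2}\chi(\varpi)$. The torsion submodule of $\MM_m(\Sigma)$
embeds in $F_{k-1}$. If it is nonzero, its support is therefore the whole
hypersurface defined by this substitution.

Choose a reduced point $x=(\beta,x_2,\dots,x_n)$, with $x_2,\dots,x_n$
different from the finitely many numbers that occur in \eqref{eq:support}. If
$x$ were in the support of $\NN/\NN_0$, then $r_1(\Sigma)$ would have a
subquotient $\chi'\otimes\sigma'$ with $\beta=q^{1/2}\chi'(\varpi)^{-1}$. This
would give
\[
e(\chi')=-1-e(\chi)<-e(\delta_1).
\]
But by the geometric lemma~\cite{HM}, $\chi'$ is the first character in a
Jacquet module of some $\delta_i$, of some $\delta_i^\vee$, or of $\sigma$. So
$e(\chi')\ge-e(\delta_1)$. Hence $\NN$ is free at $x$. By
Lemma~\ref{lem:summand}, $\MM_m(\Sigma)$ has no torsion at the point below
$x$. That point lies on the hypersurface, so there is no torsion at all.
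\end{proof}

\begin{thm}\label{thm:standard}
Let $\Sigma$ be the standard module \eqref{eq:standard}, of conductor $a$. If
$\sigma$ is not generic, then $J_m(\Sigma)=0$ for all $m$. If $\sigma$ is
generic, then there is a vector $v\in J_a(\Sigma)$ with
$Z(v)=\Delta/P^\otimes$, and $f\mapsto fv$ is an isomorphism
$\RR_{m-a}\to J_m(\Sigma)$ for every $m\ge0$.
\end{thm}
\begin{proof}
The first statement follows from Corollary~\ref{cor:tempered} and
Lemma~\ref{lem:A3}. Let $\sigma$ be generic. Then
Proposition~\ref{prop:tempered}, Lemma~\ref{lem:A3} and (F1) give
\begin{equation}\label{eq:hSigma}
h_\Sigma(t)=\frac{t^a}{(1-t)(1-t^2)^n}.
\end{equation}
Let $v$ span $J_a(\Sigma)$. The map $f\mapsto fv$ is injective by
Proposition~\ref{prop:torsionfree}. It is then bijective by \eqref{eq:dimR}.

To compute $Z(v)$, twist each $\delta_i$ by $|\det|^{z_i}$. In the compact
picture for $K_a$, the vector $v$ does not depend on $z$. Use the Jacquet
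integral as the Whittaker functional; it is holomorphic and nonzero for all
$z$. When the twisted $\delta_i$ are unitary, $v$ lies in the generic summand.
For these $z$, Proposition~\ref{prop:tempered} and (F1) give
\[
Z_z(v)=\ell_z(v)\,\Delta/P_z^\otimes .
\]
The coefficients of both power series are holomorphic in $z$, so the identity
also holds at $z=0$. There $Z(v)\ne0$, because $v$ is not torsion. We now
rescale $v$.
\end{proof}

Let $\pi$ be the Langlands quotient of $\Sigma$. The surjections
$J_m(\Sigma)\to J_m(\pi)$ commute with $\RR$. So $\pi$ has Jacobi vectors
exactly when $\sigma$ is generic and the image of $v$ is nonzero, and in that
case the image generates all of them. This proves part (2) of the main
theorem. We call the image of $v$ the \emph{newform} of $\pi$.

\section{Relations among the oldforms}\label{sec:rel}
In this section $\pi$ is irreducible and has Jacobi vectors. We keep $\Sigma$,
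$v$, $a$ and $P$ as above, and write $v_\pi$ for the newform. By
\eqref{eq:union} we have $\MM_a(\Sigma)=Hv$ and $\MM_a(\pi)=Hv_\pi$. We must
find the annihilator of $v_\pi$. Put
\[
Q(u)=(u-2)^{\lfloor m_1/2\rfloor}(u+2)^{\lceil m_{-1}/2\rceil}
\prod_{\{\beta,\beta^{-1}\},\ \beta\ne\pm1}
(u-\beta-\beta^{-1})^{\min(m_\beta,m_{\beta^{-1}})}.
\]
Its degree is $d=d(\pi)$. We have $d\le n$, since $2d\le\deg P+1\le2n+1$.

The ring $H$ is the coordinate ring of the affine space of monic polynomials
$\prod_i(u-u_i)$ of degree $n$. The multiples of $Q$ form an affine subspace
of dimension $n-d$. Let $I_Q$ be its ideal. Thus $I_Q$ is the kernel of the
substitution of the roots of $Q$ for $u_1,\dots,u_d$.

\begin{thm}\label{thm:relations}
The annihilator of $v_\pi$ in $H$ is $I_Q$. The map
$V:\MM_a(\pi)\to\MM_{a+1}(\pi)$ is zero if $P(-1)=0$, and is bijective
otherwise.
\end{thm}

Since $J_{a+2k}(\pi)=U^kH^{\le k}v_\pi$ and
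$J_{a+2k+1}(\pi)=VJ_{a+2k}(\pi)$, this gives part (3) of the main theorem. In
terms of generating series it gives
\begin{equation}\label{eq:hpi}
(1-t)(1-t^2)^n\,h_\pi(t)=
\begin{cases}
t^a(1-t^2)^d&\text{if $P(-1)\ne0$,}\\
t^a(1-t)(1-t^2)^{d-1}&\text{if $P(-1)=0$.}
\end{cases}
\end{equation}

\subsection{Construction of the relations}
\begin{lem}\label{lem:stable}
In $\MM_a(\Sigma)$ we have $\av_{L_a}(I_Qv)=0$.
\end{lem}
\begin{proof}
Let $T\in I_Q$, and suppose that $w=Tv$ is fixed by $\varpi^{k+1}L_a$ with
$k\ge0$. We show that $\av_{\varpi^kL_a}w\in I_Qv$. Repeating this, we find
that $\av_{L_a}w$ lies in $I_Qv\cap\C v=0$.

Put $w'=\av_{\varpi^kX_0}w$ and write $\av_{K_a}w'=T'v$. By
Lemma~\ref{lem:lower} it is enough to prove that $T'\in I_Q$. By
Lemma~\ref{lem:trace} and Theorem~\ref{thm:standard}, $T'$ is a constant
multiple of $\Tr\bigl(P^\otimes Z(w')/D\bigr)$.

We express this through two operators in one variable. Let
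$\mathcal A=\C[x^{\pm1}]$ and $u=x+x^{-1}$. For $\varphi\in\mathcal A$ put
\[
\theta\varphi=P\cdot(\varphi/P)_{\ge-k},\qquad
\lambda\varphi=\frac{x^{1-n}\varphi(x)}{1-x}
+\frac{x^{n-1}\varphi(x^{-1})}{1-x^{-1}} .
\]
The subscript means that we keep the terms of degree $\ge-k$ in the expansion
at $x=0$. Only finitely many terms are dropped, so
$\theta\varphi\in\varphi+P\mathcal A$. The map
$\lambda:\mathcal A\to\C[u]$ is $\C[u]$-linear.

We claim that $\lambda(P\mathcal A)\subset Q\,\C[u]$. At $x=\beta\ne\pm1$,
both terms of $\lambda(P\varphi)$ vanish to order at least
$\min(m_\beta,m_{\beta^{-1}})$. At $x=1$ and $x=-1$, the sum vanishes to order
at least $m_1-1$ and $m_{-1}$ respectively. These two orders are even, and are
twice the orders in the variable $u$. This proves the claim, and hence
\begin{equation}\label{eq:lambdatheta}
\lambda\theta\equiv\lambda\pmod Q .
\end{equation}

Let $A(x)=\prod_{i<j}(x_i-x_j)$. The smallest exponent in the alternating
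polynomial $A(x)s_\mu(x)$ is $\mu_n$, and it occurs in every monomial. So
Lemma~\ref{lem:lower} gives
\[
A(x)P^\otimes Z(w')=\theta^{\otimes n}\bigl(A(x)T\Delta\bigr).
\]
Also $A(u)=\pm U^{1-n}A(x)\prod_{i<j}(1-x_ix_j)$. This gives
$A(u)\Tr(f/D)=\pm\lambda^{\otimes n}(A(x)f)$ for $f\in S$. Therefore, up to a
nonzero constant,
\begin{equation}\label{eq:Tprime}
A(u)T'=(\lambda\theta)^{\otimes n}\bigl(A(x)T\Delta\bigr).
\end{equation}

Let $E=\C[u]/Q$, a space of dimension $d$. The alternating tensors in
$E^{\otimes d}$ form a line. A symmetric polynomial in $u_1,\dots,u_d$ acts on
this line by its value at the roots of $Q$. Let
\[
\Psi:\mathcal A^{\otimes n}\longrightarrow
E^{\otimes d}\otimes\mathcal A^{\otimes(n-d)}
\]
be given by $\lambda$ modulo $Q$ in the first $d$ variables. This map is
$H$-linear, and $I_Q$ kills the image of every alternating element. So
$\Psi(A(x)T\Delta)=0$. By \eqref{eq:lambdatheta} and \eqref{eq:Tprime}, the
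image of $A(u)T'$ in $E^{\otimes d}\otimes\C[u_{d+1},\dots,u_n]$ is zero.

The image of $A(u)$ itself is a generator of the line, tensored with
\[
\pm\prod_{j>d}Q(u_j)\prod_{d<i<j}(u_i-u_j)\ne0 .
\]
Hence $T'$ vanishes when the roots of $Q$ are substituted for
$u_1,\dots,u_d$. That is, $T'\in I_Q$.
\end{proof}

\begin{prop}\label{prop:upper}
We have $I_Qv_\pi=0$. If $P(-1)=0$, then also $Vv_\pi=0$.
\end{prop}
\begin{proof}
The representation $\pi^\vee\otimes\omega$ is the contragredient of $\Pi$. Its
Jacobi vectors are those of $\pi^\vee$ for the character $\psi^{-1}$, and at
each level they form the dual of $J_m(\pi)$. By part (2) of the main theorem
for $\psi^{-1}$, they are generated by a vector $v^\vee$ of level $a$.

The spherical Hecke operators of $G$ are their own transposes. So for
$T\in I_Q$ and $T_1\in H$, Lemma~\ref{lem:stable} gives
\[
\langle Tv_\pi,T_1v^\vee\rangle
=\langle\av_{L_a}(T_1Tv_\pi),v^\vee\rangle=0 .
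\]
The vectors $T_1v^\vee$ exhaust $(\pi^\vee\otimes\omega)^{K_a}$. Hence
$Tv_\pi=0$.

If $P(-1)=0$, then $Q(-2)=0$, and so $V^2/U=\prod_i(2+u_i)$ lies in $I_Q$. By
Lemma~\ref{lem:UV} we get $\av_{K_a}\av_{K_{a+1}}v_\pi=0$. Thus
$\av_{K_{a+1}}v_\pi$ is orthogonal to $\av_{K_{a+1}}v^\vee$. The latter spans
the dual of $J_{a+1}(\pi)$, so $Vv_\pi=0$.
\end{proof}

\subsection{There are no other relations}
Put $b(\pi)=a+2d$ if $m_{-1}$ is even, and $b(\pi)=a+2d-1$ if $m_{-1}$ is odd.
Then $b(\pi)\ge a$, and the right side of \eqref{eq:hpi} has degree at most
$b(\pi)$.

\begin{lem}\label{lem:b}
If $\pi'$ is an irreducible subquotient of $\Sigma$ that has Jacobi vectors,
then $b(\pi')=b(\pi)$.
\end{lem}
\begin{proof}
Write $P=P_0P_1$ with $P_0(0)=P_1(0)=1$, where $\beta$ is a root of $P_1$ with
multiplicity $\min(m_\beta,m_{\beta^{-1}})$. Let $g=\deg P_1$. Then
$P_1(x)/P_1(x^{-1})=(-1)^{m_1}x^g$, and so
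\[
\gamma(x)=\varepsilon(-1)^{m_1}\,x^{a+g}\,\frac{P_0(x)}{P_0(x^{-1})}.
\]
The last fraction is in lowest terms on $\C^\times$. Hence $\gamma$ determines
$P_0$, the integer $a+g$ and the sign $\varepsilon(-1)^{m_1}$.

By (F2), $\pi$ and $\pi'$ have the same $\gamma$. By
Theorem~\ref{thm:standard}, the tempered parts of both their standard modules
are generic. They have the same central character, so by (F3) they have the
same $\varepsilon$. Thus $a+g$ and the parity of $m_1$ agree for $\pi$ and
$\pi'$. By \eqref{eq:d}, $b(\pi)$ is $a+g$ if $m_1$ is even and $a+g-1$ if
$m_1$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
We use induction on $b(\pi)-a(\pi)$. By exactness,
$h_\Sigma=h_\pi+\sum h_{\pi'}$, where $\pi'$ runs over the other composition
factors of $\Sigma$ that have Jacobi vectors. Each of them has $a(\pi')>a$, by
\eqref{eq:hSigma}. By Lemma~\ref{lem:b} and induction, \eqref{eq:hpi} holds
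for each $\pi'$, with a right side of degree at most $b(\pi)$. Subtracting
from \eqref{eq:hSigma}, we get
\[
h_\pi(t)=\frac{t^aN(t)}{(1-t)(1-t^2)^n},\qquad
N(0)=1,\qquad\deg N\le b(\pi)-a\le2d ,
\]
for some polynomial $N$.

By Proposition~\ref{prop:upper}, $\MM_a(\pi)$ is a nonzero quotient of
$H/I_Q$, which is a polynomial ring in $n-d$ variables. Suppose that it is a
proper quotient. Then $d<n$ and $\dim J_m(\pi)=O(m^{n-d-1})$. So $h_\pi$ has
poles of order at most $n-d$ at $t=\pm1$. Hence $N$ is divisible by
$(1-t)^{d+1}(1+t)^d$, which contradicts $\deg N\le2d$. Therefore
$\MM_a(\pi)\cong H/I_Q$.

The map $V$ is surjective by part (2) of the main theorem. If $P(-1)=0$, it is
zero by Proposition~\ref{prop:upper}. Otherwise $Q(-2)\ne0$, so $V^2/U$ has
nonzero image in the domain $H/I_Q$, and $V$ is injective.
\end{proof}

This completes the proof of the main theorem.

\section{Translation to classical Jacobi forms}\label{sec:global}
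Let $J_{k,M}$ be the space of holomorphic Jacobi cusp forms of degree $n$,
weight $k$ and index $M\ge1$ for $\Sp_{2n}(\Z)\ltimes\Z^{2n}$; see
\cite{EZ,Ziegler}. If $\phi\in J_{k,M}$, then $\phi(M\tau,z)$ has index one
with respect to the lattice $\Z^n\oplus M\Z^n$ and its symplectic group. So
the forms of all indices lift to the adelic Jacobi group with one and the same
central character. We denote it by $\psi^{-1}$. Each $\psi_p$ has conductor
$\Z_p$.

By the theta decomposition~\cite{Ikeda}, the cusp forms with this central
character form the tensor product of $\ob$ with the space of genuine cusp
forms on $\Mp_{2n}(\A)$. Fix an orthogonal decomposition of the latter space
into irreducible representations. Strong approximation gives
\begin{equation}\label{eq:adelic}
J_{k,M}=\bigoplus_\pi\ \pi_\infty[k]\otimes\bigotimes_pJ_{\ord_pM}(\pi_p).
\end{equation}
Here $\pi_\infty[k]$ is the space of holomorphic vectors of scalar weight
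$k-\frac12$, which has dimension at most one.

For $l\ge1$, let $\RR(l)$ be the tensor product over $p$ of the local spaces
$\RR_{\ord_pl}$. Its elements map $J_{k,M}$ to $J_{k,lM}$. They are
combinations of the maps \eqref{eq:raise}, which are the classical index
raising operators of \cite{EZ,Yamazaki}. Define $J^{\mathrm{new}}_{k,M}$ to be
the orthogonal complement of
\[
\sum_{l\mid M,\ l>1}\RR(l)J_{k,M/l}.
\]
Call a summand $\pi$ \emph{relevant} if $\pi_\infty[k]\ne0$ and every $\pi_p$
satisfies the condition in part (1) of the main theorem. Its conductor is
$\prod_pp^{a(\pi_p)}$.

\begin{thm}\label{thm:global}
Let $n$, $k$ and $M$ be any positive integers.
\begin{enumerate}
\item The space $J^{\mathrm{new}}_{k,M}$ has an orthogonal basis
$\{\phi_\pi\}$, indexed by the relevant summands $\pi$ of conductor $M$. Each
$\phi_\pi$ is an eigenform of the local Hecke algebra of the Jacobi group at
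every prime, including the primes dividing $M$.
\item There is an orthogonal decomposition
\[
J_{k,M}=\bigoplus_{l\mid M}\ \
\bigoplus_{\phi_\pi\in J^{\mathrm{new}}_{k,M/l}}\RR(l)\phi_\pi .
\]
\item The space $\RR(l)\phi_\pi$ is zero if there is a prime $p$ for which
$\ord_pl$ is odd and $L(s+\frac12,\pi_p)$ has a pole at $p^{-s}=-1$. Otherwise
its dimension is
\[
\prod_{p\mid l}
\binom{n-d(\pi_p)+\lfloor\frac12\ord_pl\rfloor}{n-d(\pi_p)} .
\]
\end{enumerate}
\end{thm}
\begin{proof}
The index raising operators preserve the summands of \eqref{eq:adelic}. By
parts (1) and (2) of the main theorem, the summand for $\pi$ vanishes unless
$\pi$ is relevant and its conductor $M_\pi$ divides $M$. If $M=M_\pi$, it is a
line $\C\phi_\pi$, on which the Hecke algebras act by scalars. In general it
equals $\RR(M/M_\pi)\phi_\pi$. So it is new if $M=M_\pi$ and old otherwise.
Part (3) of the main theorem gives its dimension.
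\end{proof}

\begin{remark}
Theorem~\ref{thm:global} uses no bound towards the Ramanujan conjecture and no
classification of the discrete spectrum. It counts isomorphic summands $\pi$
separately, and we make no claim about global multiplicities.
\end{remark}

\subsection{Some examples}
Let $\chi$ be the trivial character or the unramified quadratic character of
$F^\times$.

\begin{ex}
Let $n=1$, and let $\pi$ be tempered and generic. Then $d=0$ and
$\RR=\C[U,V]$. The space $J_{a+j}(\pi)$ has the basis $U^iV^{j-2i}v_\pi$ with
$0\le2i\le j$. This is the local form of the decomposition of Skoruppa and
Zagier~\cite{SZ}.
\end{ex}

\begin{ex}
Let $\pi$ be the Langlands quotient of
\[
\chi|\cdot|^{n-1/2}\times\dots\times\chi|\cdot|^{1/2}\rtimes1,
\]
which is an even Weil representation. It satisfies the condition of part (1)
with $j=n$, and $a=0$. The roots of $P$ are $\chi(\varpi)q^i$ for
$1-n\le i\le n$. If $\chi$ is trivial, then $d=n-1$ and
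$\dim J_m(\pi)=\lfloor m/2\rfloor+1$, whatever the value of $n$. If $\chi$ is
not trivial, then $d=n$, and $\dim J_m(\pi)$ is $1$ for even $m$ and $0$ for
odd $m$.
\end{ex}

\begin{ex}
Let $\sigma$ be a generic supercuspidal representation of $\Mp_{2n-2}$ with
$L(s,\sigma)=1$. Let $\pi$ be the Langlands quotient of
$\chi|\cdot|^{1/2}\rtimes\sigma$. It satisfies the condition of part (1) with
$j=1$, and $a=a(\sigma)$. The roots of $P$ are $\chi(\varpi)$ and
$\chi(\varpi)q$. We get
\[
h_\pi(t)=\frac{t^a}{(1-t)(1-t^2)^n}\quad\text{if $\chi=1$},\qquad
h_\pi(t)=\frac{t^a}{(1-t^2)^n}\quad\text{if $\chi\ne1$}.
\]
\end{ex}

\appendix
\section{Some computations with the Weil representation}
Let $\GG_k$ be the compactly induced Gelfand--Graev representation of $\GL_k$.
We use the filtration of a representation of the mirabolic group by its
derivatives \cite[\S3]{BZ}.

\begin{lem}\label{lem:A1}
The representation $r_n(\pi\otimes\ob)$ of $\GL_n$ has an increasing
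filtration with quotients $D_j(\pi)|\det|^{1/2}\times\GG_{n-j}$, for
$j=0,\dots,n$.
\end{lem}
\begin{proof}
In the Jacobi group, $X$ commutes with $\bN_n$. So the $\bN_n$-coinvariants of
$\Pi$ form a representation of $\GL_n\ltimes X$, the mirabolic subgroup of
$\GL_{n+1}$. We restrict its filtration to $\GL_n$.

The coinvariants of $\ob$ for a character of $X$ are given by evaluation at a
point of $Y$. The point $0$ gives the top quotient $r_n(\pi)|\det|^{1/2}$. For
$j<n$, let $\mathbf U_j$ be the group of upper unipotent matrices whose first
$j$ columns are those of the identity. The $j$-th quotient is compactly
induced, without normalization, from $\GL_j\ltimes\mathbf U_j$. The inducing
space is obtained by evaluating at $y_0$ and taking twisted coinvariants of
$\pi$ under $\mathbf U_j\bN_n$.

This last group is the product of $\bN_j$ with the maximal unipotent subgroup
of $\Sp_{2n-2j}$. The character is trivial on $\bN_j$, and it is the Whittaker
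character on the other factor. So $\GL_j$ acts on the inducing space as
$\delta_{\bP_j}^{1/2}D_j(\pi)|\det|^{1/2}$. On $\GL_j$, the modulus character
$\delta_{\bP_j}$ is the product of $\delta_{\bP_n}$ with the modulus character
of the parabolic subgroup of type $(j,n-j)$ in $\GL_n$. This gives the stated
normalization.
\end{proof}

Now write $W=X_k\oplus W'\oplus Y_k$, where $X_k$ and $Y_k$ are spanned by the
first $k$ basis vectors. Realize $\ob$ on the Schwartz functions on $Y_k$ with
values in the corresponding representation $\ob'$ for $W'$. Evaluation at $0$
is invariant under $\bN_k$ and $X_k$. Evaluation at $y$ is its translate by
$(y,0)$. It follows that $g\in\bN_k$ acts on the value at $y$ through the
element
\begin{equation}\label{eq:mixed}
\bigl(w',\,-\langle g^{-1}y,y\rangle\bigr)\in W'\times F,
\end{equation}
where $w'$ is the component of $g^{-1}y$ in $W'$. Let $\rho$ and $\sigma$ be
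representations of finite length of $\GL_k$ and $\Mp_{2n-2k}$, with $\sigma$
genuine.

\begin{lem}\label{lem:A2}
There are representations $\FF_i(\sigma)$ of $\Sp_{2(n-k+i)}$, depending only
on $i$ and $\sigma$, with the following properties. We have
$\FF_0(\sigma)=\sigma\otimes\ob'$. The representation
$(\rho\rtimes\sigma)\otimes\ob$ of $G$ has an increasing filtration with
quotients
\[
\rho^{(k-j)}|\det|^{1/2}\rtimes\FF_{k-j}(\sigma),\qquad j=0,\dots,k .
\]
\end{lem}
\begin{proof}
The representation is induced from $\rho\otimes\sigma\otimes\ob|_{\bP_k}$.
Evaluation at $y=0$ gives the quotient with $j=k$. The kernel of this
evaluation is compactly induced from the stabilizer of the point
$\eta_k\in Y_k$. This stabilizer is generated by $\bN_k$, by $\Sp(W')$ and by
the mirabolic subgroup of $\GL_k$. We filter the restriction of $\rho$ to the
mirabolic subgroup by its derivatives.

The $j$-th quotient is then compactly induced from the group generated by
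$\GL_j$, by $\Sp(W')$ and by the unipotent radical of the parabolic subgroup
with Levi factor $\GL_j\times\GL_1^{k-j}\times\Sp(W')$. On the inducing space,
$\bN_j$ acts trivially, by \eqref{eq:mixed}. The group $\GL_j$ acts as
$\delta_{\bP_j}^{1/2}\rho^{(k-j)}|\det|^{1/2}$. The part of the group that
lies in $\Sp_{2n-2j}$ acts on $\sigma\otimes\ob'$, through the Jacobi group of
$W'$ and a Whittaker character of $\GL_{k-j}$. This action does not involve
$\rho$. Let $\FF_{k-j}(\sigma)$ be its compact induction to $\Sp_{2n-2j}$. The
lemma follows by induction in stages.
\end{proof}

Let $K^1(j)$ be the group of matrices in $\GL_k(\OO)$ whose last row is
congruent to $(0,\dots,0,1)$ modulo $\varpi^j$.

\begin{lem}\label{lem:A3}
We have
\[
J_m(\rho\rtimes\sigma)\cong
\bigoplus_{0\le2j\le m}\rho^{K^1(j)}\otimes J_{m-2j}(\sigma).
\]
If $\rho$ is irreducible and generic, of conductor $a(\rho)$, then
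\[
h_{\rho\rtimes\sigma}(t)=\frac{t^{2a(\rho)}}{(1-t^2)^k}\,h_\sigma(t).
\]
\end{lem}
\begin{proof}
Since $G=\bP_kK_m$, the space $J_m(\rho\rtimes\sigma)$ is the space of
$\bP_k\cap K_m$-fixed vectors in $\rho\otimes\sigma\otimes\ob^{L_m}$. Identify
$Y_k$ with $F^k$, and put $L_m'=L_m\cap W'$. Then $\ob^{L_m}$ consists of the
functions on $(\frac12\OO/\varpi^m\OO)^k$ with values in $(\ob')^{L_m'}$.

The symmetric $k\times k$ matrices $b$ with entries in $\varpi^{-m}\OO$ give
elements of $\bN_k\cap K_m$, and these act by $\psi(\pm{}^t\!yby)$. So a fixed
vector is supported on $(\varpi^{\lceil m/2\rceil}\OO/\varpi^m\OO)^k$. The
orbits of $\GL_k(\OO)$ on this set are represented by
$y=\varpi^{m-j}\eta_k$ with $0\le2j\le m$, and the stabilizer of $y$ is
$K^1(j)$.

This $y$ is a primitive vector of $\varpi^{-j}L_m$. So as $g$ runs over
$\bN_k\cap K_m$, the component $w'$ in \eqref{eq:mixed} runs over
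$\varpi^{-j}L_m'$, and the central component stays in $\OO$. The lattice
$\varpi^{-j}L_m'$ is conjugate to $L_{m-2j}'$ under $\Sp(W')$. This proves the
first statement. The second follows from the formula
\[
\sum_j\dim\rho^{K^1(j)}\,t^j=\frac{t^{a(\rho)}}{(1-t)^k}
\]
of \cite{JPSS,Reeder}.
\end{proof}

\end{document}
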